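\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand\Nat{\mathbf{N}}
\newcommand\RCA{\mathsf{RCA}}
\newcommand\ACA{\mathsf{ACA}}
\newcommand\HT{\mathsf{HT}}
\newcommand\RT{\mathsf{RT}}
\newcommand\SRT{\mathsf{SRT}}
\newcommand\FIN{\mathrm{FIN}}
\newcommand\rk{\mathrm{rk}}
\newcommand\w{\mathbf{w}}

\title{Hindman's Theorem for sums of at most two terms:\\ two colours and three jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
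Carlucci, Ko{\l}odziejczyk, Lepore and Zdanowski proved that Hindman's Theorem for sums of at most two terms and four colours implies $\ACA_0$ over $\RCA_0$. We show that two colours are enough, with no sparsity condition on the solution. The number of colours is optimal, and the result answers two questions of Dzhafarov, Jockusch, Solomon and Westrick. We then show that sums of at most two terms can code more than the Halting Set. There is a computable $32$-colouring all of whose solutions compute $\emptyset''$, and a computable finite colouring all of whose solutions compute $\emptyset'''$. It follows that, for a fixed number of colours, this restriction of Hindman's Theorem lies above Ramsey's Theorem for triples in the sense of computable reducibility, and is not computably reducible to Ramsey's Theorem for quadruples.
\end{abstract}

\section{Introduction and motivation}\label{sec:intro}

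Hindman's Theorem $\HT$ \cite{Hin} provides, for each finite colouring of the set $\Nat$ of positive integers, an infinite set whose non-empty sums of distinct elements all receive one colour. Let $\HT^{\le n}_k$ be the version for $k$ colours and sums of at most $n$ terms, and let $\HT^{\le n}$ be $\forall k\,\HT^{\le n}_k$. The case $n=2$ has a special place, since Hindman, Leader and Strauss \cite[Question 12]{HLS} asked whether it has a proof that does not yield the whole theorem. In this paper a \emph{solution} to a colouring $c$ of $\Nat$ is an infinite set $H$ such that $c$ is constant on $H\cup\{x+z: x,z\in H,\ x\ne z\}$.

We measure strength by reverse mathematics \cite{Sim} and by computability theory \cite{Soa}. Blass, Hirst and Simpson \cite{BHS} proved $\HT$ in $\ACA_0^+$. They also showed that it implies $\ACA_0$, by means of a computable colouring that codes $\emptyset'$. Dzhafarov, Jockusch, Solomon and Westrick \cite{DJSW} obtained the same lower bound for $\HT^{\le3}_3$. From $\HT^{\le2}_2$ they derived only the Stable Ramsey's Theorem $\SRT^2_2$ (using $\mathsf{B}\Sigma^0_2$; see \cite{CKLZ}), and they left the following open \cite[Section 4]{DJSW}.
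\begin{quote}
Does $\HT^{\le2}_2$ imply $\ACA_0$ over $\RCA_0$? Does it follow from $\RT^2_2$, Ramsey's Theorem for pairs and two colours?
\end{quote}
The closest earlier result is the main theorem of Carlucci, Ko{\l}odziejczyk, Lepore and Zdanowski \cite{CKLZ}, which says that $\HT^{\le2}_4$ implies $\ACA_0$. Their proof spends one bit of the colour on the coding. It spends a second bit on making the solution \emph{apart}, so that the digits of its elements occupy disjoint intervals. Our first result does both jobs with a single bit.

\begin{theorem}\label{thm:two}
$\HT^{\le2}_2$ implies $\ACA_0$ over $\RCA_0$. There is a computable $2$-colouring of $\Nat$ all of whose solutions compute $\emptyset'$.
\end{theorem}

Since $\RT^2_2$ does not imply $\ACA_0$ \cite{SS}, this settles both questions. No parameter can be lowered. The version with one colour is trivial, the version with one term is the pigeonhole principle, and the version for sums of exactly two terms follows from $\RT^2_2$.

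Two recent papers concern the complexity of solutions to the full theorem. Liao \cite{Liao} constructed a computable instance of $\HT$ with no $\Pi^0_3$ solution, and one of $\HT^{\le3}$ with no $\Delta^0_3$ solution. Liu and Patey \cite{LP} proved that no arithmetical instance of $\HT$ codes a non-arithmetical set. The strongest coding result recorded in \cite{LP} is the coding of $\emptyset'$ from \cite{BHS}. Our second result goes two jumps further, with sums of at most two terms.

\begin{theorem}\label{thm:jumps}
\begin{enumerate}
\item There is a computable $32$-colouring of $\Nat$ all of whose solutions compute $\emptyset''$.
\item For some $K\in\Nat$ there is a computable $K$-colouring of $\Nat$ all of whose solutions compute $\emptyset'''$.
\end{enumerate}
Both statements relativize to every oracle.
\end{theorem}

We use two ideas from earlier work. One is to colour by the parity of the number of gaps between digits in which some enumeration takes place. It comes from \cite{BHS}, and we use it in the form given in \cite{CKLZ}, where the colour of $x$ is compared with that of $x+z$ for a much later $z$. The other, from \cite{DJSW}, is to exclude unwanted solutions by a sign that changes under doubling. The approximations in Section~\ref{sec:triple} are the usual ones from priority arguments on trees.

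Section~\ref{sec:two} proves Theorem~\ref{thm:two}. Sections~\ref{sec:double} and~\ref{sec:triple}, which do not depend on it, prove the two parts of Theorem~\ref{thm:jumps}. Section~\ref{sec:conclusion} compares the results with Ramsey's Theorem and says what we could not prove. We write $\Nat_0$ for $\Nat\cup\{0\}$. A non-zero integer $m$ is written as $2^{\lambda(m)}o(m)$ with $o(m)$ odd.

\section{Two colours}\label{sec:two}

We argue in $\RCA_0$ throughout this section. The colouring will be a sum $\varepsilon+g$ modulo $2$. The sign $\varepsilon$ changes under doubling, while $g$ carries the coding and is invariant under doubling. To make this possible we replace divisibility by powers of $2$ with divisibility by odd numbers.

\subsection{A substitute for apartness}

Let $F_n=2^{2^n}+1$ and $M_n=2^{2^n}-1=F_0\cdots F_{n-1}$. For $w\in\Nat$ let $\nu(w)$ be the largest $n$ such that $M_n\mid w$. The numbers $F_n$ are odd and pairwise coprime. Hence $F_{\nu(w)}\nmid w$, $\nu(2w)=\nu(w)$, and $\nu(w)\le o(w)$.

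Let $n=\nu(w)$. Then $2^{2^n}w\equiv-w\not\equiv w\pmod{F_n}$, so the sequence $(2^jw\bmod F_n)_{j\ge0}$ has least period $2^{n+1}$, which is even. Let $\varepsilon(w)$ be the parity of the first $j$ at which this sequence takes its minimum. Then
\[
\varepsilon(2w)\ne\varepsilon(w).
\]
If $s>\nu(w)$, both $\nu(w)$ and $\varepsilon(w)$ are determined by $w\bmod M_s$.

\begin{lemma}\label{lem:rigid}
Let $s\ge2$ and let $y,y'\le s$ be odd positive integers. If $y'\equiv2^jy\pmod{M_s}$ for some $j$, then $y=y'$.
\end{lemma}

\begin{proof}
Since $2^{2^s}\equiv1\pmod{M_s}$, we may assume $0\le j\le2^{s-1}$, exchanging $y$ and $y'$ if necessary. Both $y'$ and $2^jy$ are then less than $M_s$. So they are equal, and $j=0$.
\end{proof}

\subsection{Exceptional sets}

We would like $g$ to change its value when a multiple of $M_s$ is added to a small odd number $y$. Invariance under doubling forbids this for the numbers $2^jy$. We must also spare their pairwise sums, or these numbers would form a computable solution. This leads to the following sets.

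\begin{definition}
For odd $y\in\Nat$ and $w\in\Nat$, let $\partial_y(w)=o(o(w)-y)$ if $o(w)\ne y$, and let $\partial_y(w)=y$ otherwise. Put
\[
E_s(y)=\{w\in\Nat: o(w)\equiv y\text{ and }\partial_y(w)\equiv y\pmod{2^s}\}.
\]
\end{definition}

Membership in $E_s(y)$ depends only on $o(w)$, and $E_s(y)$ contains every $2^jy$.

\begin{lemma}\label{lem:pair}
Let $A\subseteq\Nat$ be infinite and let $S\ge1$. There are distinct $x,z\in A$ with $x\equiv z\pmod{M_S}$ such that, for all $s\le S$ and all odd $y\le S$,
\[
x\in E_s(y)\iff x+z\in E_s(y).
\]
\end{lemma}

\begin{proof}
It is enough to get $o(x+z)\equiv o(x)$ and $\partial_y(x+z)\equiv\partial_y(x)$ modulo $2^S$. We use the following observation on non-zero integers $m,m'$.
\begin{itemize}
\item[$(*)$] Suppose that $\lambda(m')\ge\lambda(m)+S$, or that $\lambda(m')=\lambda(m)$ and $o(m')\equiv o(m)\pmod{2^{S+1}}$. Then $m+m'\ne0$ and $o(m+m')\equiv o(m)\pmod{2^S}$.
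\end{itemize}

Suppose first that $\lambda$ is unbounded on $A$. Take a long finite sequence in $A$ such that $\lambda(z)\ge2x+2S$ whenever $x$ precedes $z$. By the finite pigeonhole principle it has terms $x<z$ with $x\equiv z\pmod{M_S}$ and $\min(o(x),S+1)=\min(o(z),S+1)$. We have $o(x+z)=o(x)+2^eo(z)$ with $e\ge x+2S$. If $o(x)=y$, then $o(z)=y$, so $\partial_y(x+z)=y=\partial_y(x)$. If $o(x)\neq y$, then $\lambda(o(x)-y)\le x+S$, and $(*)$ applies to $o(x)-y$ and $2^eo(z)$.

Now suppose that $\lambda$ is bounded on $A$, so that $o$ is unbounded. The finite pigeonhole principle gives distinct $x,z\in A$ with $o(x),o(z)>S$ such that
\[
x\equiv z\pmod{M_S},\qquad\lambda(x)=\lambda(z),\qquad o(x)\equiv o(z)\pmod{2^{S+1}},
\]
and such that for each odd $y\le S$ the numbers $m=o(x)-y$ and $m'=o(z)-y$ satisfy $\lambda(m)\equiv\lambda(m')\pmod S$ and $o(m)\equiv o(m')\pmod{2^{S+1}}$. Then $o(x+z)=(o(x)+o(z))/2$, which is congruent to $o(x)$ modulo $2^S$. Moreover $o(x+z)-y=(m+m')/2$, and $(*)$ applies to $m$ and $m'$ in one order or the other.
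\end{proof}

The next lemma shows that a single large $z$ cannot produce exceptions for two different odd parts.

\begin{lemma}\label{lem:separate}
Let $x,x'<2^{t-2}$, $z\ge2^{3t}$ and $s,s'\ge2t$. If $x+z\in E_s(o(x))$ and $x'+z\in E_{s'}(o(x'))$, then $o(x)=o(x')$.
\end{lemma}

\begin{proof}
Put $y=o(x)$ and $y'=o(x')$. There is $a\ge2t$ such that
\[
x+z\equiv2^ay+r\pmod{2^{a+2t}},\qquad\text{where $r=0$, or $r=2^vy$ with $v\le a-2t$.}
\]
Indeed, if $o(x+z)=y$, take $a=\lambda(x+z)$ and $r=0$. Otherwise take $v=\lambda(x+z)$ and $a=v+\lambda(o(x+z)-y)$. Choose $a',r',v'$ in the same way for $x'$, and assume by symmetry that $a\le a'$. With $D=r-x+x'$ we have $|D|<2^{a-t-1}$ and
\[
2^ay+D\equiv2^{a'}y'+r'\pmod{2^{a+2t}}.
\]
If $r'=0$ or $v'\le a-t$, then $D-r'$ is a multiple of $2^a$ of absolute value less than $2^a$. So $D=r'$. In the remaining case $v'>a-t$ and $a'>a+t$. Then $2^ay+D\equiv2^{v'}y'\pmod{2^{a+t}}$, so $2^{a-t}\mid D$ and $D=0$.

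In both cases $2^ay\equiv2^by'\pmod{2^{a+t}}$ for some $b$. As $y$ and $y'$ are odd and less than $2^t$, this gives $b=a$ and $y=y'$.
\end{proof}

\subsection{The colouring}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $f:\Nat\to\Nat$ be injective. It suffices to show that the range of $f$ exists \cite[Lemma III.1.3]{Sim}. For each $N$ the set $\{s:f(s)<N\}$ is bounded, by strong $\Sigma^0_1$ bounding \cite[Exercise II.3.14]{Sim}.

Say that a pair $(s,y)$, with $y\le s$ odd, \emph{captures} $w$ if
\[
f(s)<\nu(w)<s,\qquad w\equiv2^jy\pmod{M_s}\text{ for some }j<2^s,\qquad w\notin E_s(y).
\]
By Lemma~\ref{lem:rigid}, $y$ is then determined by $s$ and $w$. Also $s<w$, since otherwise the same lemma would give $o(w)=y$ and hence $w\in E_s(y)$. So the pairs capturing $w$ can be found by a bounded search, and they satisfy $y<w$. Define $g$ by recursion:
\[
g(w)=\begin{cases}
0&\text{if no pair captures }w,\\
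1-g(y)&\text{if $(s,y)$ is the pair capturing $w$ with the largest $s$.}
\end{cases}
\]
The numbers $w$ and $2w$ are captured by the same pairs, so $g(2w)=g(w)$. Let $H$ be a solution to $c=\varepsilon+g\bmod2$.

\begin{claim}\label{cl:nu}
For every $N$, the set $A=\{x\in H:\nu(x)<N\}$ is finite.
\end{claim}

Suppose not. Let $S\ge N$ bound all $s$ with $f(s)<N$, and take $x,z\in A$ as in Lemma~\ref{lem:pair}. Since $x+z\equiv2x\pmod{M_S}$, we have $\nu(x+z)=\nu(x)$ and $\varepsilon(x+z)\ne\varepsilon(x)$. A pair capturing $x$ or $x+z$ has $y\le s\le S$, and then $M_s\mid M_S$. So these two numbers are captured by the same pairs, and $g(x+z)=g(x)$. Hence $c(x+z)\ne c(x)$, a contradiction.

\begin{claim}\label{cl:bound}
Let $x,x'\in H$ satisfy $\nu(x),\nu(x')\ge N$ and $o(x)\ne o(x')$. Put $t=\max(x,x')+2$. Then every $s_0$ with $f(s_0)<N$ is less than $2t$.
\end{claim}

Suppose not. Let $s$ be largest with $f(s)<\nu(x)$, and let $s'$ be largest with $f(s')<\nu(x')$. Then $s,s'\ge2t$. By Claim~\ref{cl:nu} there is $z\in H$ with $z\ge2^{3t}$ and $\nu(z)\ge s,s'$. As $x+z\equiv x\pmod{M_s}$ and $s>\nu(x)$, the numbers $x$ and $x+z$ have the same $\nu$ and the same $\varepsilon$.

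If $x+z\notin E_s(o(x))$, then $(s,o(x))$ captures $x+z$, and no pair with a larger first coordinate does. This gives $g(x+z)=1-g(o(x))=1-g(x)$, so $c(x+z)\ne c(x)$. Therefore $x+z\in E_s(o(x))$. Likewise $x'+z\in E_{s'}(o(x'))$. This contradicts Lemma~\ref{lem:separate} and proves the claim.

To decide whether $m$ is in the range of $f$, search $H$ for $x,x'$ as in Claim~\ref{cl:bound} with $N=m+1$. They exist by Claim~\ref{cl:nu}, because $o(w)\ge\nu(w)$. Then check whether $f(s)=m$ for some $s<2t$. Thus the range of $f$ exists by $\Delta^0_1$ comprehension. For the second statement, let $f$ be a computable enumeration of $\emptyset'$.
\end{proof}

\section{The double jump}\label{sec:double}

From now on we work in ordinary mathematics, and every argument relativizes. Let $\FIN$ be the set of non-empty finite subsets of $\Nat_0$. A \emph{solution} to a colouring of $\FIN$ is an infinite family $H=\{x_0,x_1,\dots\}$ with $\max x_i<\min x_{i+1}$ such that all sets $x_i$ and $x_i\cup x_j$ have the same colour. A solution to a product of colourings is a solution to each factor.

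As in \cite[Section 2]{CKLZ}, one extra bit takes us back to $\Nat$. Given a $k$-colouring $c$ of $\FIN$, colour $w\in\Nat$ by the parity of $\lambda(w)$ together with the $c$-colour of its set of binary digits. Two elements of a solution cannot agree both in $\lambda$ and in their odd part modulo $4$, since their sum would have $\lambda$ larger by one. So $\lambda$ tends to infinity along the solution. Hence every solution to this $2k$-colouring computes a solution to $c$.

\subsection{Ranks and words}

Given a solution $H$, we fix a non-principal ultrafilter on $H$. It is used only in verifications. ``Almost all $x$'' refers to this ultrafilter, and ``almost all pairs $(x,z)$'' means: for almost all $x$, for almost all $z$. For $r:\FIN\to\Nat_0\cup\{\infty\}$, let
\[
r^{(1)}=\lim_x r(x),\qquad r^{(2)}=\lim_x\lim_z r(x\cup z),
\]
with limits taken along the ultrafilter in the compact space $\Nat_0\cup\{\infty\}$.

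\begin{lemma}\label{lem:rank}
Let $r_0,r_1,\dots:\FIN\to\Nat_0\cup\{\infty\}$ be uniformly computable. There is a computable $2$-colouring of $\FIN$ such that the following holds for each of its solutions. If $r_i^{(2)}=r_i^{(1)}+1$ for all $i$, then $r_i^{(1)}=\infty$ for all $i$.
\end{lemma}

\begin{proof}
Colour $y$ by the parity of $R(y)=\min(\{\min y\}\cup\{i+r_i(y):i\le\min y\})$. We have $R^{(1)}=\min_i(i+r_i^{(1)})$ and $R^{(2)}=\min_i(i+r_i^{(2)})=R^{(1)}+1$. If $R^{(1)}$ were finite, then $x$ and $x\cup z$ would have different colours for almost all pairs.
\end{proof}

Call $\psi:\FIN\to\mathbb Z$ \emph{additive} on $H$ if $\psi(x\cup z)=\psi(x)+\psi(z)$ for almost all pairs.

\begin{corollary}\label{cor:additive}
Let $\psi_0,\psi_1,\dots:\FIN\to\mathbb Z$ be uniformly computable. There is a computable $2$-colouring of $\FIN$ such that the following holds for each of its solutions $H$. If all $\psi_i$ are additive on $H$, then for each $i$ we have $4\mid\psi_i(x)$ for almost all $x$.
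\end{corollary}

\begin{proof}
Let $r_i$ be the $2$-adic valuation of $\psi_i$. If $\psi_i(x)$ converges to the $2$-adic integer $\alpha$, then $\psi_i(x\cup z)$ converges to $2\alpha$. So Lemma~\ref{lem:rank} applies.
\end{proof}

\begin{definition}
A \emph{$d$-word} is a finite sequence of elements of $\Nat_0^d$, called letters. For $d\ge1$, the \emph{value} of a letter is its first coordinate. Two positions of a word are equivalent if they have the same value and no smaller value occurs between them. The equivalence classes are the \emph{runs}. Deleting the first coordinate turns each run into a $(d-1)$-word, called a \emph{child}; its value is the value of the run. A $0$-word has no children.
\end{definition}

The runs are the nodes of the Cartesian tree of the values \cite{Vui}, with ties merged. All positions of least value form a single run, which gives the \emph{least child}. We write $W^0=W$, and $W^{j+1}$ for the least child of $W^j$.

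Letters are compared lexicographically. The \emph{gaps} of $y=\{y_0<\dots<y_r\}$ are the intervals $[y_{i-1},y_i)$. Given $\sigma:\Nat_0\to\Nat_0^d$, the \emph{$\sigma$-word} $\w(y)$ lists the minima of $\sigma$ on the successive gaps of $y$. Put $\sigma^*(n)=\min_{t\ge n}\sigma(t)$. For fixed $x$ and all $z$ with $\min z$ large enough,
\begin{equation}\label{eq:concat}
\w(x\cup z)=\w(x)\,\sigma^*(\max x)\,\w(z).
\end{equation}

\subsection{Coding by the number of runs}

The following proposition gives Theorem~\ref{thm:jumps}(1).

\begin{proposition}\label{prop:double}
There is a computable $16$-colouring of $\FIN$ such that every solution $H$ computes $\emptyset''$ and has the following property. For each total function $F\le_T\emptyset'$, all but finitely many $x\in H$ satisfy $F(\min x)<\max x$.
\end{proposition}

\begin{proof}
Let $(V_{e,n})_{n}$ be the $e$-th uniformly c.e.\ sequence of sets, where each set has at most $t$ elements at stage $t$. Fix $a$ and consider the $(a+1)^2$ sets $V_{e,n}$ with $e,n\le a$. Let $L_a$ be the number of finite ones, and let $n_{a,j}(t)$ be the $j$-th smallest of their sizes at stage $t$. Let $h_a(t)$ be the least $j\ge0$ with $n_{a,j+1}(t+1)>n_{a,j+1}(t)$, or $(a+1)^2$ if there is none. Then $\liminf_th_a(t)=L_a$. We shall ensure that
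\begin{equation}\label{eq:long2}
h_a(t)\ge L_a\qquad\text{whenever $x\in H$, $a=\min x$ and $t\ge\max x$.}
\end{equation}

This is enough. By \eqref{eq:long2}, $\max x$ bounds the size of every finite $V_{e,n}$ with $e,n\le\min x$. For total $F\le_T\emptyset'$, the Limit Lemma gives $e$ such that each $V_{e,n}$ is finite and has more than $F(n)$ elements. This proves the stated property. Applying it to the settling time of $\emptyset'$, we see that $H$ computes $\emptyset'$. Finally, take $x\in H$ with $\min x\ge e,n$. Then $V_{e,n}$ is finite exactly when its size is at most $\max x$, and $\emptyset'$ decides this. So $H$ computes $\emptyset''$.

Let $\w_a(y)$ be the $h_a$-word of $y$ and let $R_a(y)$ be its number of runs. The colouring is a product of three factors.

The first factor is the one used in \cite{CKLZ}. Call $t\ge n$ \emph{$n$-critical} if, for some $a\le n$, the value $h_a(t)$ is not taken by $h_a$ on $[n,t)$. For each $n$ there are finitely many such $t$. Colour $y$ by the parity of the number of its gaps that contain a $(\min y)$-critical number. Let $x\in H$, and let $z\in H$ lie beyond $x$ and all $(\min x)$-critical numbers. Since $x$ and $x\cup z$ have the same colour, all these numbers are less than $\max x$.

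Consequently, for each $a$ and almost all $x$, the least value in $\w_a(x)$ is $L_a$, and $h_a^*(\max x)=L_a$. For almost all pairs, the concatenation \eqref{eq:concat} therefore merges the two least runs and keeps all other runs separate. So $R_a-1$ is additive on $H$. The second factor is given by Corollary~\ref{cor:additive} for the functions $R_a-1$. It ensures that, for each $a$, we have $R_a(z)\equiv1\pmod4$ for almost all $z$.

The third factor colours $y$ by $R_{\min y}(y)\bmod4$. Suppose that \eqref{eq:long2} fails for $x$, so that $s=h_a^*(\max x)<L_a$. For almost all $z$, the runs of $\w_a(x\cup z)$ are those of $\w_a(x)s$ together with those of $\w_a(z)$. Appending $s$ adds at most one run. Hence $R_a(x\cup z)-R_a(x)$ is $1$ or $2$ modulo $4$, a contradiction.
\end{proof}

\section{The triple jump}\label{sec:triple}

We keep the same plan. If $x$ ends too early, the middle letter in \eqref{eq:concat} is too small, and we want this to change the colour. The number of runs is now replaced by a finite label, computed from the whole tree of children. The label is designed to ignore the middle letter by itself, but to react to the word $\w(z)$ that follows it.

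\subsection{Labels}

Fix a \emph{threshold} $T\in\{2,3,4\}$ and an element $\zeta\in\mathbb F_4\setminus\mathbb F_2$. All notions in the next definition depend on $T$ and are defined by recursion on $d$.

\begin{definition}
A $d$-word is \emph{visible} if it has at least $T$ children or has a visible child. Let $W$ be visible, with visible children $C_1,\dots,C_k$. If $k\ge1$, let $C_1$ be the \emph{leading} one: it has the least value among them, and in case of a tie it begins first. We give $W$ a \emph{label} $(u,v,m)\in\mathbb F_4\times\mathbb F_4\times\mathbb F_2$, and possibly a \emph{pending position}. Let $(u_i,v_i,m_i)$ be the label of $C_i$.
\begin{enumerate}
\item If $k=0$, then $(u,v)=(\zeta,0)$. Otherwise
\begin{equation}\label{eq:label}
u=u_1+\zeta\sum_{i=2}^k(u_i+u_1+1),\qquad v=v_1+\sum_{i=2}^k(v_i+u_1).
\end{equation}
\item If $k$ is even, $W$ has no \emph{candidate}. If $k$ is odd and $C_1$ has a pending position, then that position, regarded as a position of $W$, is the candidate of $W$. If $k$ is odd and $C_1$ has none, the candidate is the last position of $W$ that precedes the beginning of $C_1$ and has a smaller value than $C_1$, provided there is one.
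\item $W$ is \emph{marked} if it has a candidate and the initial segment of $W$ ending at the candidate is visible. If $W$ has a candidate and is not marked, the candidate is its pending position. Otherwise $W$ has no pending position.
\item $m=\sum_im_i+1$ if $W$ is marked, and $m=\sum_im_i$ otherwise.
\end{enumerate}
The \emph{status} of a word is its label if it is visible, and ``invisible'' otherwise. A word is \emph{good} if it is visible, has $u+v=\zeta$ and $m=0$, and has no pending position. A family of visible words \emph{cancels} if each label occurs in it an even number of times.
\end{definition}

There are $33$ statuses. Since $1+(k-1)\zeta\ne0$, the pair $(u,v)$ in \eqref{eq:label} is an injective function of each $(u_i,v_i)$ when the other pairs are fixed.

\begin{lemma}\label{lem:good}
\begin{enumerate}
\item A visible word whose visible children cancel is good.
\item A word whose least child is good and whose other visible children cancel is good.
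\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $k$ is even, so there is no candidate and $m=0$. If $k=0$ we are done. Otherwise $\sum_{i\ge2}u_i=u_1$ and $\sum_{i\ge2}v_i=v_1$, so $u=u_1+\zeta$ and $v=u_1$. In (2), the least child is the leading one and both sums in \eqref{eq:label} vanish. No position has a smaller value, so there is no candidate and $m=0$.
\end{proof}

\begin{lemma}\label{lem:letter}
For every word $W$ and letter $s$, the words $W$ and $Ws$ have the same status for all but at most one threshold.
\end{lemma}

\begin{proof}
Call $W$, its children, their children and so on the \emph{descendants} of $W$. Appending $s$ lengthens a chain of descendants. At most one old descendant gains a child, and it gains only one. Each new descendant has at most one child. Exclude the threshold $T$ for which the descendant that gains a child had exactly $T-1$ children.

For the other thresholds, the new descendants are invisible and no old one changes its visibility. The values and beginnings of visible children are unchanged, as are all initial segments ending at old positions. By induction on $d$, all candidates, marks, pending positions and labels are unchanged.
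\end{proof}

Let $\pi\in\Nat_0^J$ with $J\le d$. A letter is \emph{to the left of} $\pi$ if its first $J$ coordinates lexicographically precede $\pi$. A $d$-word $Z$ is \emph{balanced along} $\pi$ if its least letter extends $\pi$, the word $Z^J$ is good, and for each $j<J$ the visible children of $Z^j$ other than $Z^{j+1}$ cancel.

\begin{lemma}\label{lem:graft}
Let $Z$ be balanced along $\pi$, and let $Y$ be a word whose last letter $s$ is to the left of $\pi$. Then $Y$ and $YZ$ have different statuses.
\end{lemma}

\begin{proof}
Here $J\ge1$. By Lemma~\ref{lem:good}(2), $Z^j$ is good for all $j\le J$. We show by induction on $J$ that $YZ$ is visible and that the following hold.
\begin{enumerate}
\item[(i)] If $Y$ is invisible, then $YZ$ has $u+v=\zeta$ and $m=0$, and its pending position is the position of $s$.
\item[(ii)] If $Y$ is visible, then either $Y$ and $YZ$ differ in $(u,v)$, or they differ in $m$ and have the same pending position (possibly none).
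\end{enumerate}

Let $e$ be the first entry of $\pi$. It is the least value in $Z$, and the value of $s$ is at most $e$. If the value of $s$ is less than $e$, let $C$ be the empty word. If it equals $e$, let $C$ be the child of $Y$ containing $s$. In the latter case $J\ge2$, and the induction hypothesis applies to $C$ and $Z^1$. Put $C'=CZ^1$.

In both cases $C'$ is visible. The children of $YZ$ are the children of $Y$ other than $C$, the word $C'$ with value $e$, and the children of $Z$ other than $Z^1$. The children in the last group have values greater than $e$, and the visible ones cancel. They affect neither the choice of the leading child, nor the parity of the number of visible children, nor any of the sums. We therefore ignore them.

\smallskip\noindent\emph{Case 1: $C$ is visible.} Then $Y$ is visible, and $YZ$ has the same visible children, with $C'$ in the role of $C$. If $C$ and $C'$ differ in $(u,v)$, so do $Y$ and $YZ$, by injectivity. Otherwise $C$ and $C'$ differ in $m$ and have the same pending position. Then $Y$ and $YZ$ have the same candidate, if any, and it lies in $Y$. So they agree in being marked or not, they have the same pending position, and they differ in $m$.

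\smallskip\noindent\emph{Case 2: $C$ is invisible.} This includes the case where $C$ is empty. The word $C'$ is an additional visible child, and its label $(u',v',m')$ satisfies $u'+v'=\zeta$ and $m'=0$. If $C'$ is leading and $YZ$ has an odd number of visible children, then the candidate of $YZ$ is the position of $s$. For non-empty $C$ this follows from (i). For empty $C$ it holds because $Z^1$ has no pending position and all values in $Z$ are at least $e$.

If $Y$ is invisible, it has no visible children. Then $C'$ is leading, $YZ$ is not marked, and (i) follows. So suppose that $Y$ is visible, with $k$ visible children labelled as in \eqref{eq:label}.
\begin{itemize}
\item If $C'$ is not leading, then $(u,v)$ changes by $(\zeta(u'+u_1+1),\,v'+u_1)$. This is non-zero because $u'+v'\ne1$.
\item If $C'$ is leading and $k$ is odd, then $v$ changes from $\sum_iv_i$ to $\sum_iv_i+u'+v'$, which is different.
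\item If $C'$ is leading and $k$ is even, then $Y$ has no candidate, whereas $YZ$ is marked. So $m$ changes, and neither word has a pending position.
\end{itemize}
This proves (ii).
\end{proof}

\subsection{Forcing words to be good}

We next define a rank whose large values guarantee goodness. To a non-empty word $C$ we attach an integer vector $\tau(C)$. Its first coordinate is $1$. Its second coordinate is $1$ if $C$ has at least two letters, and $0$ otherwise. For each threshold $T$ and label $\ell$ it has a further coordinate: the number of $i<|C|$ such that exactly one of the initial segments of $C$ of lengths $i$ and $i+1$ has status $\ell$ for $T$. This coordinate is odd precisely when $C$ has status $\ell$ for $T$. For empty $C$ put $\tau(C)=0$.

Let $\mathcal E$ be the set of $0$--$1$ vectors whose first two coordinates are not both $1$, and whose $(T,\ell)$-coordinates vanish for all but at most one $T$. By Lemma~\ref{lem:letter},
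\begin{equation}\label{eq:step}
\tau(Cs)-\tau(C)\in\mathcal E\qquad\text{for every word $C$ and letter $s$.}
\end{equation}
Let $N(W)$ be the sum of $\tau(C)$ over the children $C$ of $W$. Its first coordinate is the number of children.

\begin{definition}
If $W$ has no children, put $\rk(W)=0$. Otherwise put $\rk(W)=\theta_W(N(W))$. Here, for an integer vector $N$ with first coordinate $N_1$, the number $\theta_W(N)$ is given by the first applicable clause:
\[
\theta_W(N)=\begin{cases}
1+\theta_W\bigl((N-\delta)/2\bigr)&\text{if $N_1\ge1$ and $N\equiv\delta\pmod2$ with $\delta\in\mathcal E$,}\\
\rk(W^1)&\text{if $N_1\ge1$ and $N\equiv\tau(W^1)\pmod2$,}\\
0&\text{otherwise.}
\end{cases}
\]
\end{definition}

The recursion terminates because the first clause lowers $N_1$. The function $\theta_W$ depends only on $W^1$. By induction on $q$, the number $\min(\theta_W(N),q)$ depends on $N$ only through $N\bmod2^q$ and $\min(N_1,2^q)$.

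\begin{lemma}\label{lem:rankgood}
A $d$-word $W$ with $\rk(W)\ge d+3$ is visible for every threshold and good for all but at most one.
\end{lemma}

\begin{proof}
We use induction on $d$; the case $d=0$ is vacuous. If $W$ has at least four children, it is visible. If it has at most three, then two uses of the first clause would bring $N_1$ to $0$ and give rank $2$. So the second clause is reached after at most one use of the first. Hence $\rk(W^1)\ge d+2$, so $W^1$ and $W$ are visible.

If the first clause applies to $N(W)$, then the visible children of $W$ cancel for all but at most one threshold, and Lemma~\ref{lem:good}(1) applies. Otherwise the second clause applies. Then $\rk(W^1)=\rk(W)$, and the visible children other than $W^1$ cancel for every threshold. Apply the induction hypothesis and Lemma~\ref{lem:good}(2).
\end{proof}

\subsection{The colouring}

\begin{proof}[Proof of Theorem~\ref{thm:jumps}(2)]
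Let $J_a=|\emptyset'''\cap[0,a)|$. The statement $J_a\ge j$ is $\Sigma^0_3$. So there are uniformly computable functions $h_{a,j}$, for $1\le j\le a+1$, such that
\[
\liminf_th_{a,j}(t)<\infty\iff j\le J_a.
\]
(Write the statement as ``some set in a given uniformly c.e.\ sequence is infinite''. Let $h_{a,j}(t)$ be the least index $i\le t$ of a set that grows at stage $t$, or $t$ if there is none.)

Define $\sigma_a(t)\in\Nat_0^{a+1}$ one coordinate at a time. Given its first $j$ coordinates, let $t^-$ be the last earlier stage at which $\sigma_a$ had the same first $j$ coordinates, or $-1$ if there is none. The next coordinate is the minimum of $h_{a,j+1}$ on $(t^-,t]$.

If a string of length $j\le a$ is extended by infinitely many $\sigma_a(t)$, the corresponding intervals $(t^-,t]$ partition $\Nat_0$. So along these stages the next coordinate has the same $\liminf$ as $h_{a,j+1}$. Let $\pi_a$ be the string of the $J_a$ finite $\liminf$s. It follows that:
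\begin{itemize}
\item $\sigma_a(t)$ extends $\pi_a$ for infinitely many $t$, and is to the left of $\pi_a$ for only finitely many;
\item each proper extension of $\pi_a$ is extended by $\sigma_a(t)$ for only finitely many $t$.
\end{itemize}
Let $\w_a(y)$ now denote the $\sigma_a$-word of $y$. We colour $\FIN$ by the product of four computable colourings.
\begin{enumerate}
\item[(a)] The colouring of Proposition~\ref{prop:double}.
\item[(b)] The colouring of Corollary~\ref{cor:additive} for the following functions. For all $j\le a$ and $\rho\in\Nat_0^{j+1}$, and with $Y=\w_a(y)$, take the function $|Y^{j+1}|+1$ and each coordinate of $N(Y^j)-\tau(Y^{j+1})$. Each of these is redefined to be $0$ unless $Y$ is non-empty and its least letter extends $\rho$.
\item[(c)] The colouring of Lemma~\ref{lem:rank} for the functions $r_a(y)=\rk(\w_a(y))$.
\item[(d)] The statuses of $\w_{\min y}(y)$ for the three thresholds.
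\end{enumerate}
Let $H$ be a solution. In the next three claims, $a$ is arbitrary and we omit it as a subscript. For a pair $(x,z)$ we write $X=\w(x)$, $Z=\w(z)$ and $s=\sigma^*(\max x)$. For almost all pairs, $W=\w(x\cup z)$ equals $XsZ$.

\begin{claim}\label{cl:generic}
For almost all pairs, the least letter of $X$, the letter $s$ and the least letter of $Z$ all extend $\pi$, and their $(J+1)$-th coordinates increase strictly in this order. These coordinates tend to infinity.
\end{claim}

For large $n$ the letter $\sigma^*(n)$ extends $\pi$, and its $(J+1)$-th coordinate tends to infinity with $n$. For such $n$, let $F(n)$ be the last $t$ at which $\sigma(t)$ agrees with $\sigma^*(n)$ on the first $J+1$ coordinates. Put $F(n)=0$ for the remaining $n$. Then $F\le_T\emptyset'$, so (a) gives $F(\min x)<\max x$ for almost all $x$. For such $x$ the least letter of $X$ is $\sigma^*(\min x)$, and $s$ has a larger $(J+1)$-th coordinate. The same description applies to the least letter of $Z$, which proves the claim.

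Write $s^j$ for $s$ with its first $j$ coordinates deleted. By Claim~\ref{cl:generic}, for almost all pairs we have $W^j=X^js^jZ^j$ for all $j\le J$. For $j<J$, the children of $W^j$ other than the least one are those of $X^j$ and those of $Z^j$, other than their least ones. The children of $W^J$ are those of $X^Js^J$ together with those of $Z^J$. Using \eqref{eq:step}, we get
\begin{equation}\label{eq:top}
W^{J+1}=X^{J+1},\qquad N(W^J)=N(X^J)+N(Z^J)+\delta\quad\text{with }\delta\in\mathcal E.
\end{equation}

\begin{claim}\label{cl:neutral}
For almost all pairs, each $Y\in\{X,Z,W\}$ satisfies $N(Y^j)\equiv\tau(Y^{j+1})\pmod2$ for all $j<J$, and $\rk(Y)=\rk(Y^J)$.
\end{claim}

If $\rho$ is an initial segment of $\pi$, the functions in (b) are additive on $H$ by the description just given. For any other $\rho$ they vanish at $x$, $z$ and $x\cup z$ for almost all pairs, by Claim~\ref{cl:generic}. So all the functions in (b) are additive. By Corollary~\ref{cor:additive} they are divisible by $4$ at $x$ and $z$, and hence at $x\cup z$. This gives the congruences, and also $|Y^{j+1}|\ge3$ for $j<J$. So the first two coordinates of $N(Y^j)$ are odd, the second clause applies to $N(Y^j)$, and $\rk(Y^j)=\rk(Y^{j+1})$.

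\begin{claim}\label{cl:balanced}
For almost all $z$, the word $Z$ is balanced along $\pi$ for at least two thresholds.
\end{claim}

Fix $q$. For almost all pairs, $N(X^J)\equiv N(Z^J)\pmod{2^{q+1}}$, and the first coordinates of these vectors are either equal or both at least $2^q$. So their average $N'$ is an integer vector that agrees with $N(X^J)$ modulo $2^q$ and has the same value of $\min(N_1,2^q)$. By \eqref{eq:top}, $\theta_{W^J}=\theta_{X^J}$ and $N(W^J)=2N'+\delta$. Together with Claim~\ref{cl:neutral} this gives $\rk(W)=1+\theta_{X^J}(N')$, and therefore
\[
\min(\rk(W),q+1)=1+\min(\rk(X),q).
\]
As $q$ and $a$ are arbitrary, $r_a^{(2)}=r_a^{(1)}+1$ for all $a$. By (c), $\rk(Z^J)=\rk(Z)$ tends to infinity. Lemma~\ref{lem:rankgood} now shows that $Z^J$ is good for at least two thresholds. The cancellation required at each $j<J$ is given by Claim~\ref{cl:neutral}.

\begin{claim}\label{cl:long3}
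For every $x\in H$, with $a=\min x$, the letter $s=\sigma_a^*(\max x)$ extends $\pi_a$.
\end{claim}

Otherwise $s$ is to the left of $\pi_a$. Let $X=\w_a(x)$. By Claim~\ref{cl:balanced}, choose $z\in H$ such that $\w_a(x\cup z)=XsZ$ and $Z$ is balanced along $\pi_a$ for two thresholds. By Lemma~\ref{lem:letter}, for one of these thresholds $X$ and $Xs$ have the same status. By Lemma~\ref{lem:graft}, $XsZ$ has a different status. So $x$ and $x\cup z$ receive different colours under (d), a contradiction.

We can now compute $\emptyset'''$ from $H$. By (a), $H$ computes $\emptyset''$. Given $x\in H$, put $a=\min x$ and compute $s=\sigma_a^*(\max x)$. By Claim~\ref{cl:long3}, $J_a$ is the length of the longest initial segment of $s$ that is extended by infinitely many $\sigma_a(t)$. This length can be found with $\emptyset''$. Then enumerate $\emptyset'''$ relative to $\emptyset''$ until $J_a$ elements below $a$ have appeared. This determines $\emptyset'''\cap[0,a)$, and $a$ can be taken arbitrarily large. Passing from $\FIN$ to $\Nat$ gives the theorem with $K=2\cdot16\cdot2\cdot2\cdot33^3$.
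\end{proof}

\section{Conclusion and some open questions}\label{sec:conclusion}

Table~\ref{tab:results} sets the new lower bounds beside the earlier ones. A principle \emph{codes} a set if it has a computable instance all of whose solutions compute that set.

\begin{table}[ht]
\centering
\caption{Lower bounds for sums of at most two terms, without apartness.}\label{tab:results}
\smallskip
\begin{tabular}{l||c|c}
\hline
Principle & Earlier bound & Bound proved here\\
\hline
$\HT^{\le2}_2$ & implies $\SRT^2_2$, using $\mathsf B\Sigma^0_2$ (\cite{DJSW}) & implies $\ACA_0$, codes $\emptyset'$ (Th.~\ref{thm:two})\\
$\HT^{\le2}_{32}$ & codes $\emptyset'$ (\cite{CKLZ}) & codes $\emptyset''$ (Th.~\ref{thm:jumps})\\
$\HT^{\le2}_K$ & codes $\emptyset'$ (\cite{CKLZ}) & codes $\emptyset'''$ (Th.~\ref{thm:jumps})\\
\hline
\end{tabular}
\end{table}

Recall that $\mathsf Q\le_{\mathrm c}\mathsf P$ if each instance $I$ of $\mathsf Q$ computes an instance of $\mathsf P$ every solution to which, joined with $I$, computes a solution to $I$. Let $\RT^n_k$ be Ramsey's Theorem for $k$-colourings of $n$-element sets.

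\begin{corollary}
With $K$ as in Theorem~\ref{thm:jumps}, for every $k$ we have $\RT^3_k\le_{\mathrm c}\HT^{\le2}_K$ and $\HT^{\le2}_K\not\le_{\mathrm c}\RT^4_k$.
\end{corollary}

\begin{proof}
Every instance $I$ of $\RT^3_k$ has a solution that is $\Pi^0_3$ in $I$, and hence computable from $I'''$ \cite{Joc}. So the first statement follows from Theorem~\ref{thm:jumps}(2) relativized to $I$. For $n\ge2$, every computable instance of $\RT^n_k$ has a solution that does not compute $\emptyset^{(n-1)}$ \cite[Section 12]{CJS}. The case $n=4$ gives the second statement.
\end{proof}

Theorem~\ref{thm:two} is optimal in the number of colours and in the number of terms. We do not claim that Theorem~\ref{thm:jumps} is optimal, and we prove no upper bounds. The natural goal would be to code every finite jump, and we fall short of it. Our argument needs the fact that a sufficiently late word has no letter to the left of $\pi_a$. We have not found approximations to the fourth jump with a corresponding property.

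\begin{question}
Is there, for every $n$, a computable finite colouring of $\Nat$ all of whose solutions compute $\emptyset^{(n)}$? Does $\HT^{\le2}$ imply $\ACA_0'$, that is, the existence of $X^{(n)}$ for all $X$ and $n$?
\end{question}

The invariance under doubling on which Section~\ref{sec:two} rests is not shared by the run counts of Section~\ref{sec:double}, so the two methods do not combine directly.

\begin{question}
Is there a computable $2$-colouring of $\Nat$ all of whose solutions compute $\emptyset''$?
\end{question}

\end{document}
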